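# Infinitely many smooth structures on four-manifolds with arbitrary fundamental group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be any closed oriented smooth 4-manifold. We prove that $M\#n(S^2\times S^2)$ is homeomorphic to infinitely many distinct minimal symplectic manifolds, for every large $n$ that makes $b^+-b_1$ odd. If $\pi_1M$ is residually finite and contains an involution or a nonabelian free group, there are infinitely many smooth structures for every large $n$. For finite groups the bounds are uniform in $M$. We also construct a closed nonorientable 4-manifold with infinitely many smooth structures, answering a question of Baykur.

## 1. Introduction

Does every closed smoothable 4-manifold have infinitely many smooth structures, up to diffeomorphism? The best previous results are the following.

- **Simply connected manifolds.** The answer is yes in large ranges with $b^+$ odd; see [Pa1, BH] and their references. Bauer's theorem [Bau] reaches $b^+\equiv2 \pmod 4$. Infinitely many cases with $b^+$ and $b^-$ even remain open.
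- **Finite groups.** Baykur–Stipsicz–Szabó [BSS] treat $\pi_1=\mathbb Z/(4k+2)$ with odd intersection form, with seven possible exceptions for each $k$. Ladu–Tagliente [LT] treat $\mathbb Z/4k$ with non-spin universal cover and $b^\pm\ge15$. They also construct some irreducible examples with even $b^+$ and group $\mathbb Z/2\times G$, for each finite $G$. For $\mathbb Z/2$ see also [LLP, ArM].
- **Arbitrary groups.** Every finitely presented group is the fundamental group of *some* symplectic 4-manifold [Go], and of *some* infinite exotic families [Pa2]. These constructions do not prescribe the stable homeomorphism class, or even the fundamental class in $H_4(\pi_1)$. Fine–Panov [FP] show that every closed oriented 4-manifold receives a map of some positive degree from a symplectic one.
- **Nonorientable manifolds.** For each $N$, Baykur [Ba2] constructs a closed nonorientable 4-manifold with at least $N$ smooth structures. He asks whether one can have infinitely many [Ba2, Question 7].

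Write $M_n=M\#n(S^2\times S^2)$. For a group $\pi$, let $\pi_\infty$ be the intersection of its finite-index subgroups.

**Theorem A.** *Let $M$ be a closed connected oriented smooth 4-manifold with fundamental group $\pi$. For all sufficiently large $n$:*

1. *If $b^+(M_n)-b_1(M)$ is odd, then $M_n$ is homeomorphic to infinitely many pairwise non-diffeomorphic minimal symplectic manifolds.*
2. *If $\pi$ has a subgroup that is isomorphic to $\mathbb Z/2$ or to the free group $F_2$ and meets $\pi_\infty$ trivially, then $M_n$ has infinitely many smooth structures, for either parity of $n$.*
3. *If $b_1(M)=0$ and $b^+(M_n)\equiv2\pmod4$, then $M_n$ has infinitely many smooth structures.*

The parity condition in (1) is necessary for an almost complex structure. It is therefore the only stable topological obstruction to a symplectic structure on a smoothable oriented 4-manifold. By the theorems of Malcev and Tits, (2) applies to all linear fundamental groups except the virtually solvable ones without 2-torsion.

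**Theorem B.** *For each finite group $G$ there is a constant $C$ with the following property. Let $M$ be a closed oriented smooth 4-manifold with $\pi_1M\cong G$, and put $b=\min(b^+,b^-)$.*

1. *Suppose $|G|$ is even or $b$ is odd. If $b_2(M)\ge\frac32|\sigma(M)|+C$, then $M$ has infinitely many irreducible smooth structures.*
2. *Suppose $|G|$ is even or $4\nmid b$. If the universal cover of $M$ is not spin and $b\ge C$, then $M$ has infinitely many smooth structures.*

**Theorem C.** *There is a closed nonorientable 4-manifold with infinitely many smooth structures.*

The proof of Theorem A also strengthens the theorem of Gompf and, in dimension four, that of Fine–Panov.

**Corollary D.** *Every closed connected oriented smooth 4-manifold receives a degree one map from a minimal symplectic 4-manifold that induces an isomorphism on fundamental groups.*

We do not estimate our constants, so we do not improve the numerical bounds of [BSS, LT] for cyclic groups. We also do not settle the simply connected case with $b^+\equiv b^-\equiv0\pmod 4$.

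**Method.** We convert $M$ into a Lefschetz fibration while controlling its normal bordism class. We then restore $\pi_1$ by Gompf's torus sums and apply Kreck's stable classification. The removal of negative singular fibres is related to the subtraction of fibrations in [EKKOS]. The parity is changed in one of two ways: by an anti-symplectic involution, in the spirit of [LLP, BSS, LT], or by a sum along a graph. Smooth structures are distinguished by genus bounds in a covering space, an idea taken from [DHHRS].

Manifolds are smooth and connected unless stated otherwise, and $\approx$ denotes homeomorphism. We call $X$ and $X'$ *stably* diffeomorphic or homeomorphic if $X_r$ and $X'_s$ are, for some $r$ and $s$.

## 2. Nuclei and a detection criterion

We use three standard facts throughout.

**(F1)** Any fibre sum of closed symplectic 4-manifolds $Y,Y'$ along symplectic tori $T,T'$ of square zero is symplectic [Go]. Away from the gluing region, the form is unchanged on $Y$ and is multiplied by a nonzero constant on $Y'$. If $Y$ and $Y'$ are minimal, so is the sum [Us]. The numbers $\chi$ and $\sigma$ add. If $Y'\setminus T'$ is simply connected, the sum has fundamental group $\pi_1Y/\langle\!\langle\pi_1T\rangle\!\rangle$.

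**(F2)** If $Y$ is closed and symplectic with $b^+>1$, its canonical class $\kappa$ has Seiberg–Witten invariant $\pm1$ [Ta]. Hence a closed oriented surface $S\subset Y$ with $g(S)\ge1$ and $S^2\ge0$ satisfies $2g(S)-2\ge|\kappa\cdot S|$ [KM, MST].

**(F3)** Two compact simply connected oriented smooth 4-manifolds with the same homology sphere boundary and isomorphic intersection forms are homeomorphic relative to the boundary [Fr, Bo].

A *nucleus* is a compact simply connected oriented 4-manifold $N$, with homology sphere boundary and intersection form $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$, together with a torus $T\subset\operatorname{int}N$ of square zero such that $N\setminus T$ is simply connected. The meridian of $T$ bounds in $N\setminus T$, so some closed surface $A\subset N$ meets $T$ once.

A nucleus in a symplectic manifold $(Y,\omega)$ is *Lagrangian* if $T$ is. In that case, correct a Thom form of $A$ by an exact form to obtain a closed 2-form $\eta$, supported in $\operatorname{int}N$, that restricts to an area form on $T$. Then $T$ is symplectic for both $\omega+\epsilon\eta$ and $\omega-\epsilon\eta$ when $\epsilon>0$ is small, with opposite orientations.

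The basic example is Gompf's nucleus $N(2)$, which is $T^2\times D^2$ with three 2-handles attached. The K3 surface contains two disjoint copies of $N(2)$. It has a symplectic form for which one of the two tori is symplectic and the other is Lagrangian [GM, Go].

Let $K_m$ be a fibred knot of genus $m\ge1$. Knot surgery [FS] replaces $\nu T$ by $S^1\times(S^3\setminus\nu K_m)$, gluing the longitude of $K_m$ to the meridian of $T$. The result $N[m]$ is simply connected. Its second homology has a basis consisting of a parallel copy of $T$ and the surface $A'$ formed from $A$ and a Seifert surface. Since $A'^2=A^2$, (F3) gives $N[m]\approx N$ relative to the boundary. For $N\subset X$, we write $X[m]\approx X$ for the surgered manifold.

The next lemma uses the change of sign employed by Smith [Sm].

**Lemma 2.1.** *Let $Y$ be closed and symplectic. Let $Y[m]$ be obtained by knot surgery in several disjoint Lagrangian nuclei, and let $T$ be the torus of one of them. Then $Y[m]$ has two symplectic forms whose canonical classes satisfy*
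$$\kappa_+-\kappa_-=4m\,\mathrm{PD}[T].$$
*If $Y$ is minimal, so is $Y[m]$.*

*Proof.* Knot surgery is a fibre sum with $S^1\times S^3_0(K_m)$. This is an aspherical symplectic bundle over $T^2$ with fibre of genus $m$, and the sum is taken along a symplectic section. Make all the tori symplectic as above. Use the two signs in the nucleus $N$ containing $T$, and fixed choices elsewhere. By (F1) we get two symplectic forms that agree outside $N[m]$, and the claim about minimality.

Since $\partial N$ is a homology sphere, it suffices to compare $\kappa_\pm$ on $T$ and $A'$. Both vanish on $T$. The formula for the canonical class of a symplectic sum [IP] gives
$$\kappa_\pm\cdot A'=\kappa_Y\cdot A\pm\big((2m-2)+2\big).\qquad\square$$

Let $X$ be a closed 4-manifold, possibly nonorientable. Write $\widetilde X$ for the cover corresponding to $(\pi_1X)_\infty$. It is orientable. Its deck group is residually finite, so each compact subset of $\widetilde X$ embeds in a finite cover of $X$.

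**Definition.** A family of disjoint nuclei in $X$ is *admissible* if $\widetilde X$ can be oriented so that the following holds. Every compact $C\subset\widetilde X$ has a neighbourhood that embeds, preserving orientation, in a closed symplectic 4-manifold with $b^+>1$, in such a way that all lifts of the nuclei contained in $C$ become Lagrangian.

For example, the family is admissible if some finite cover of $X$ is symplectic with $b^+>1$ and all the lifted nuclei are Lagrangian.

**Proposition 2.2.** *If $N\subset X$ is an admissible nucleus, then the homeomorphic manifolds $X[m]$ represent infinitely many diffeomorphism types.*

*Proof.* For a closed 4-manifold $X$ containing a nucleus, let $I(X)$ be the image of $H_2(\widetilde X;\mathbb Z)\to H_2(X;\mathbb Z/2)$. Let $\mathcal G(X)$ be the least $g\ge1$ with this property: for each orientation of $\widetilde X$, the group $I(X)$ is spanned by the images of embedded closed oriented surfaces in $\widetilde X$ of genus $g$ and nonnegative square.

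This number is a diffeomorphism invariant. It is finite, because $I(X)$ is finite and we can make the square of a class positive by adding a large even multiple of a positive class from a lifted nucleus.

In $X[m]$, the class $A'$ lies in $I(X[m])$ and meets $T$ once. So any spanning family contains a surface $S$ whose image has odd intersection with $T$. Then $S\cdot\widetilde T\ne0$ for some lift $\widetilde T$.

The cover $\widetilde{X[m]}$ is obtained from $\widetilde X$ by knot surgery in every lift of $N$. Hence $S$ lies in the surgered version of a compact set $C\subset\widetilde X$ that contains every lift it meets. Use the orientation and the embedding $C\subset Y$ given by admissibility, and perform the same surgeries in $Y$. Lemma 2.1 and (F2) give
$$2g(S)-2\ \ge\ \max_\pm|\kappa_\pm\cdot S|\ \ge\ 2m\,|S\cdot\widetilde T|\ \ge\ 2m.$$
Thus $\mathcal G(X[m])>m$. $\square$

## 3. Proof of Theorem C

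In a nonorientable manifold a nucleus lifts with both orientations. We therefore need one that is compatible with symplectic geometry in both.

**Lemma 3.1.** *There is a nucleus $P$ such that each of $P$ and $\overline P$ embeds as a Lagrangian nucleus in a Weinstein domain.*

*Proof.* We use the $W^+$-modification of a 2-handle [AM; AY, §4]. It takes place near one point of the attaching circle. It adds a 1-handle and a Weinstein 2-handle that cancel homotopically, and it reroutes the attaching circle over the new 1-handle. This raises the Thurston–Bennequin number, relative to the framing, by any prescribed amount. Attaching a further 2-handle and 3-handle undoes the modification. So the modified handlebody embeds in the original one, inducing an isomorphism on homology.

Suppose a nucleus $N$ is built from $\nu T=T^2\times D^2$ with 1- and 2-handles. Regard $\nu T$ as the disc cotangent bundle of $T$, and modify all the added 2-handles until they can be attached as Weinstein handles. We obtain a Weinstein domain $N'$ with $\nu T\subset N'\subset N$, in which $T$ is Lagrangian. The modifications change neither the intersection form nor the fundamental group of the complement of $T$. Hence $N'$ is again a nucleus built from $\nu T$ with 1- and 2-handles.

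Apply this to $N(2)$ to obtain $N'$. Since $T^2\times D^2$ has an orientation-reversing diffeomorphism preserving $T$, we can apply it again to $\overline{N'}$. This gives a Weinstein nucleus $\overline P\subset\overline{N'}$. Then $P$ lies in the Weinstein domain $N'$, as required. $\square$

Choose a flag triangulation of $\partial P$, with vertex set $V$, and let $W$ be its right-angled Coxeter group. Davis's reflection construction gives a smooth 4-manifold $\mathcal D=(W\times P)/\!\sim$ with the following properties [Da; DHHRS, §3].

- The group $W$ acts smoothly, properly and cocompactly, and its generators reverse orientation.
- Each point stabilizer is conjugate to a subgroup generated by at most four commuting generators.
- The chambers $wP$ can be ordered so that each meets the union of its predecessors in a boundary 3-ball.

Thus $\mathcal D$ is exhausted by boundary connected sums of copies of $P$ and $\overline P$. In particular it is simply connected.

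Following [Ba2], let $\rho:W\to(\mathbb Z/2)^V$ be the abelianization, and let $a$ be a sum of five distinct basis vectors. The finite-index subgroup $H=\rho^{-1}\{0,a\}$ acts freely and contains orientation-reversing elements. So $X=\mathcal D/H$ is closed and nonorientable. Coxeter groups are residually finite, so $\widetilde X=\mathcal D$.

Let $N\subset X$ be a slightly shrunken chamber. A compact subset of $\mathcal D$ lies in the interior of a boundary sum of at least two chambers. By Lemma 3.1, this sum embeds in a boundary sum of Weinstein domains, with all its tori Lagrangian. That sum is again Weinstein, so it embeds symplectically in a closed symplectic manifold [EH]. The closed manifold contains two disjoint nuclei, and hence has $b^+>1$.

Therefore $N$ is admissible, and Proposition 2.2 proves Theorem C. $\square$

## 4. From $M$ to a Lefschetz fibration

From now on $M$ is closed and oriented, and $\pi=\pi_1M$.

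### Bordism over $M$

Let $\nu_M$ be the normal bundle of $M$ in a Euclidean space. An *$M$-structure* on an oriented manifold $X$ is a map $f:X\to M$ together with a spin structure on $TX\oplus f^*\nu_M$. Such structures are carried along homotopies of $f$, and they restrict to submanifolds with framed normal bundle. The manifold $M$ has a tautological one. Where $f$ is constant, an $M$-structure is a spin structure.

For closed 4-manifolds with $M$-structures, write $X\sim X'$ if their bordism classes differ by the class of a spin manifold with constant map.

**Lemma 4.1.** *If $X\sim M$, then $f$ has degree one and $\sigma(X)\equiv\sigma(M)\pmod{16}$. If moreover $\sigma(X)=\sigma(M)$ and $f$ is an isomorphism on $\pi_1$, then $X$ and $M$ are stably diffeomorphic.*

*Proof.* The signature identifies $\Omega_4^{\rm Spin}$ with $16\mathbb Z$. This gives the first claim, and shows under the further hypotheses that $X$ and $M$ are bordant.

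A degree one map is onto on $H_2(-;\mathbb Z\pi)$, so $f$ is onto on $\pi_2$. Thus $X$ and $M$ have bordant 2-connected normal structures in $M\times B\mathrm{Spin}\to BSO$. By Kreck's theorem [Kr], closed 4-manifolds with bordant 2-connected normal structures are stably diffeomorphic. $\square$

Suppose that framed closed surfaces in $X$ and $X'$ are both identified with $\Sigma$, and that the two induced $M$-structures agree after a homotopy. Then the fibre sum has an $M$-structure. It is bordant to $X\sqcup X'$, by attaching $\Sigma\times D^2\times I$ to $(X\sqcup X')\times I$.

Changing one framing by $u\in H^1(\Sigma;\mathbb Z)$ changes the induced spin structure by $u$ mod 2. So **compatible framings exist whenever the two maps $\Sigma\to M$ are homotopic.** We always use such framings.

### Marked fibrations

An *achiral* Lefschetz fibration may have both positive and negative critical points. A *Lefschetz fibration* has only positive ones. We take the critical values to be distinct.

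A *marked fibration* is an achiral Lefschetz fibration $E\to B$, with closed fibre $\Sigma$ and closed base, such that:

- all vanishing cycles are homotopically nontrivial in $\Sigma$;
- $E$ has an $M$-structure;
- $E$ contains a product subbundle $D\times B$, with $D\subset\Sigma$ a disc, on which $f$ is constant.

The following two operations preserve these properties and the $\sim$-class.

- *Adding a handle to the base.* Sum along a regular fibre with $\Sigma\times T^2$. Give this manifold the product of the $M$-structure of $\Sigma$ and a bounding spin structure on $T^2$, so that it is null-bordant.
- *Adding a handle to the fibre.* Sum along a section $\{d\}\times B$, where $d\in D$, with the spin manifold $T^2\times B$. Afterwards $f$ is constant on a product subbundle $(D\#T^2)\times B$.

**Proposition 4.2.** *There is a marked Lefschetz fibration $E\sim M$.*

*Proof.* **Step 1: an achiral fibration.** Baykur [Ba1], building on Etnyre–Fuller [EF], shows that $M$ is the union of a positive and a negative allowable Lefschetz fibration over the disc, which induce the same open book on their common boundary. Let $F$ be the page. Gluing the two pieces only along the pages gives
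$$M=W\cup(\partial F\times B^3).$$
Here $W\to S^2$ is an achiral Lefschetz fibration with fibre $F$, essential vanishing cycles, and boundary $\partial F\times S^2$.

A fibre $F\subset M$, framed by the base, inherits an $M$-structure. Its boundary is the structure on $\partial F$ framed by $B^3$. We may therefore attach $F\times B^3$ to $M\times I$ along $\partial F\times B^3$ and extend the $M$-structure. This is a bordism from $M$ to
$$E=W\cup(\overline F\times S^2).$$
The manifold $E$ fibres over $S^2$, and the fibre is the double of $F$. The double retracts onto $F$, so the vanishing cycles remain essential. On $\overline F\times S^2$ the map $f$ factors through $\overline F$, so we can make it constant on some $D\times S^2$. Thus $E$ is marked.

**Step 2: isolating a negative critical point.** Let $\Delta\subset B$ be a small disc about a negative critical value, with vanishing cycle $c$. Add three handles to the fibre. Then $f$ is constant on $D\times B$ and on a disjoint product subbundle $D'\times B$, where $D'$ has genus three and one boundary circle.

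Join $c$ to $D'$ by an arc. Let $R$ be a regular neighbourhood of the union of $c$, the arc and $D'$, disjoint from $D$. It has genus three and two boundary circles. Over $\Delta$, the fibration is the union of a product and a fibration $P_-\to\Delta$ with fibre $R$.

The inclusion $D'\subset P_-$ is a homotopy equivalence. We can therefore homotope $f$ to be constant on $P_-$. Then $P_-$ is spin. Let $\mathfrak s$ be the induced spin structure on $R$.

Let $\Gamma\subset\operatorname{Mod}(R)$ consist of the mapping classes that lift to automorphisms of $\mathfrak s$ equal to the identity near $\partial R$. There are finitely many spin structures relative to $\partial R$, so $\Gamma$ has finite index. The spin structure on $P_-$ provides such a lift of its monodromy $t_c^{-1}$, because each circle $\{q\}\times\partial\Delta$ with $q\in\partial R$ bounds the disc $\{q\}\times\Delta$. Hence $t_c\in\Gamma$.

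Putman [Pu, Theorem A] proves that in genus at least three, with any number of boundary components, a power of a Dehn twist lying in a finite-index subgroup vanishes in the first real homology of that subgroup. So $t_c$ has finite order in $H_1(\Gamma;\mathbb Z)$. For some $r\ge1$ and $\phi_i,\psi_i\in\Gamma$ we thus have
$$t_c^{-1}=t_c^{\,r-1}\prod_{i=1}^h[\phi_i,\psi_i].\tag{1}$$

**Step 3: removing the critical point.** Add $h$ handles to the base inside $\Delta$. This turns $\Delta$ into a surface $\Delta_h$, and $P_-$ into a spin manifold $P\to\Delta_h$ on which $f$ is constant. All the sections $\{q\}\times\Delta_h$ with $q\in\partial R$ inherit the same spin structure $\mathfrak t$.

Equation (1) defines a Lefschetz fibration $P'\to\Delta_h$ with fibre $R$, with $r-1$ positive critical points, and with the same fibred boundary as $P$. We claim that the spin structure on $\partial P$ extends over $P'$.

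Away from small discs around the critical values, the monodromy lies in $\Gamma$. There $\mathfrak s$ and $\mathfrak t$ determine a spin structure on the total space. Over each small disc, $P'$ is a copy of $P_-$ with the orientation of the base reversed, and so it is spin.

A spin structure on the mapping torus over the boundary of such a disc is determined by its restrictions to $R$ and to one circle $\{q\}\times S^1$. From both sides, these are $\mathfrak s$ and the bounding structure. So the spin structures glue.

The resulting structure agrees with that of $P$ on a fibre and on the sections $\{q\}\times\Delta_h$. These carry $H_1(\partial P)$, which proves the claim.

Replace $P$ by $P'$ and extend $f$ by the constant map. The bordism class changes by the spin manifold $P'\cup\overline P$. The new fibration is marked and has one fewer negative critical point. Repeat Steps 2 and 3 until none remain. $\square$

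## 5. Restoring the fundamental group

**Lemma 5.1.** *Let $p:E\to B$ be a Lefschetz fibration with a section. Let $U_i\times V_i\subset E$ be disjoint products of compact surfaces on which $p$ is the projection to $V_i\subset B$. Let $u_i\subset U_i$ and $v_i\subset V_i$ be nonseparating simple closed curves. Then $E$ has a symplectic form for which all the tori $u_i\times v_i$ are symplectic.*

*Proof.* The Thurston–Gompf construction [GS, §10.2] gives a closed 2-form $\eta$ that is positive on the fibres and standard near the critical points. For any such form, $\eta+Cp^*\omega_B$ is symplectic when $C$ is large.

Choose closed 1-forms $\alpha_i$ and $\beta_i$, compactly supported in the interiors of $U_i$ and $V_i$, that are positive along $u_i$ and $v_i$. They exist because the curves are nonseparating. The forms $\alpha_i\wedge\beta_i$ vanish on the fibres and have disjoint supports.

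For large $\lambda$, the form $\eta+\lambda\sum\alpha_i\wedge\beta_i$ is an area form on every torus. Now add a large multiple of $p^*\omega_B$, which vanishes on the tori. $\square$

**Proposition 5.2.** *Let $E$ be a marked Lefschetz fibration with $f_*:\pi_1E\to\pi$ onto, and let $\alpha\in\pi$. There is a symplectic manifold $X\sim E$ such that:*

1. *$f_*:\pi_1X\to\pi$ is an isomorphism;*
2. *$X$ and all its finite covers are minimal;*
3. *$X$ contains at least six disjoint Lagrangian nuclei, on which $f$ is constant;*
4. *$X$ contains a symplectic torus $T_0$ of square zero, disjoint from these nuclei, on which $f$ is the projection to a circle followed by a loop representing $\alpha$.*

*Proof.* The group $\pi_1E$ is generated by the fibre $\Sigma$ and the section. So $\pi_1\Sigma\to\pi$ is onto. Its kernel is normally generated by finitely many immersed loops. Choose also a loop representing $\alpha$.

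Arrange that each loop has a double point and that all its double points lie in $D$. Add a handle to the fibre at each double point, and send one strand over it. Each loop is now simple and nonseparating; different loops may still intersect.

After including the standard curves of the new handles, we have nonseparating simple closed curves $\gamma_1,\dots,\gamma_k$ that normally generate the kernel. We also have one, $\gamma_0$, that represents $\alpha$.

Add a handle to the base if it is a sphere. Choose nonseparating simple closed curves $z_1,\dots,z_k\subset B$ that normally generate $\pi_1B$. By repeating entries, we may assume that both lists have the same length $k\ge2$.

Shrink $D$ so that it misses the $\gamma_j$, and choose a disc $\Delta\subset B$ of regular values that misses the $z_j$. Put $\Sigma^\circ=\Sigma\setminus\operatorname{int}D$ and $B^\circ=B\setminus\operatorname{int}\Delta$. Inside $D$, add handles $H_1,\dots,H_k$ to the fibre, with standard curves $a_j,b_j$. Inside $\Delta$, add handles $L_0,\dots,L_k$ to the base, with standard curves $x_j,y_j$.

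The resulting fibration $E'$ contains the tori
$$\gamma_j\times x_j\subset\Sigma^\circ\times L_j,\qquad a_j\times z_j\subset H_j\times B^\circ,\qquad b_j\times y_j\subset H_j\times L_j\tag{2}$$
for $1\le j\le k$. It also contains $T_0=\gamma_0\times x_0\subset\Sigma^\circ\times L_0$. All these product regions are disjoint, so Lemma 5.1 makes all the tori symplectic.

The map $f$ is null-homotopic on each of the $3k$ tori in (2). Sum with a K3 surface along each of them, using the symplectic torus from §2. Call the result $X$. Then $X\sim E$, and (4) holds. Each K3 surface contributes its Lagrangian nucleus, which gives (3).

By (F1), the sums kill all the curves appearing in (2). The curves $x_j,y_j,z_j$ with $j\ge1$ normally generate the group of the section, apart from the handle $L_0$. The curves $\gamma_j,a_j,b_j$ normally generate the kernel of the map from the fibre group to $\pi$.

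To deal with $L_0$, we enlarge the configuration before choosing the symplectic form and making the sums. Add two more handles $H',H''$ to the fibre, with curves $a',b'$ and $a'',b''$. Add two more tori,
$$a'\times x_0\subset H'\times L_0,\qquad a''\times y_0\subset H''\times L_0,\tag{3}$$
and two further tori,
$$b'\times y_1\subset H'\times L_1,\qquad b''\times y_1\subset H''\times L_1.\tag{4}$$
These four product regions are disjoint from each other and from the earlier ones, and $f$ is constant on them. We include their tori among those summed with K3 surfaces, so $X$ is formed with $3k+4$ sums in all. Properties (3) and (4) of the proposition are unaffected.

Now the whole group of the section is killed, as is the kernel of the map from the fibre group to $\pi$. So $\pi_1X$ is a quotient of $\pi$, and $f_*$ is a left inverse of the quotient map. This proves (1).

A Lefschetz fibration with essential vanishing cycles over a base of positive genus is minimal [St]. This applies to $E'$. It also applies to the finite covers of $E'$ induced from $M$, after a perturbation that separates critical values. Every finite cover of $X$ is a sum of such a cover with K3 surfaces. So (2) follows from (F1). $\square$

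Propositions 4.2 and 5.2, with Lemma 4.1, prove **Corollary D**.

## 6. Signature and Euler characteristic

A *block* is a closed simply connected spin symplectic 4-manifold, together with a symplectic torus of square zero whose complement is simply connected. The K3 surface is a block with $(\chi,\sigma)=(24,-16)$.

The spin fibre sum of two blocks is a block, using a parallel copy of the torus. Indeed, the complement of that copy consists of two simply connected pieces glued to two boundary components of $T^2\times(\text{pair of pants})$.

Much sharper versions of the next lemma are known [Pa1, BH]. We include a short proof.

**Lemma 6.1.** *Every multiple of $16$ is the signature of a block. For all large $j$ there is a block with $(\chi,\sigma)=(4j,0)$.*

*Proof.* Let $E$ be a spin surface bundle with a section of square zero, fibre genus $g\ge1$ and base genus $h\ge1$. Apply the construction of Proposition 5.2 with $M=S^4$ and $f$ constant. We may use the standard curves, with any $k\ge2\max(g,h)$. The new fibre has genus $g+k+2$ and the new base has genus $h+k+1$. After making the torus of one nucleus symplectic, we obtain a block with
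$$\chi=4(g+k+1)(h+k)+24(3k+4),\qquad \sigma=\sigma(E)-16(3k+4).\tag{5}$$

There is a surface bundle of positive signature with a section of square zero [Ha, EKKOS]. After passing to a finite cover of the base, its monodromy preserves a spin structure on the fibre. The monodromy fixes a disc, so it lifts canonically to the spin bundle, and the total space is spin.

Sum $r$ copies of this bundle along sections, and pull back to an $r$-fold cover of the base. The signature is multiplied by $r^2$, while both genera are $O(r)$. For large $r$, (5) gives a block of positive signature. Sums of this block and K3 realize every multiple of $16$.

Next take $k=4$, and let $Z(g,h)$ be the block obtained from a product bundle, for $g,h\in\{1,2\}$. By (5), the sum of $Z(1,1)$ and $Z(2,2)$ has the same signature as the sum of $Z(1,2)$ and $Z(2,1)$, and its Euler characteristic is larger by $4$.

Add to each of these a block of the opposite signature. We get blocks with $(\chi,\sigma)=(4q,0)$ and $(4q+4,0)$ for some $q>0$. Their sums realize $(4j,0)$ for all $j\ge q^2$. $\square$

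To *insert* a block $Z$ in a nucleus $N\subset X$ is to form the spin fibre sum along the two tori. The new piece is simply connected. Its form is even and indefinite, with rank $2+\chi(Z)$ and signature $\sigma(Z)$. By (F3),
$$X\#_TZ\approx X\#Z\#(S^2\times S^2).\tag{6}$$
In particular, $X\#_TZ\approx X_{2j}$ if $Z$ has $(\chi,\sigma)=(4j,0)$.

Insertion in a Lagrangian nucleus is a symplectic operation. It preserves minimality and does not change the form outside the nucleus. Consequently, after insertion in one member of an admissible family, the remaining members are admissible: perform the same insertions in the symplectic manifolds of the definition.

A *model* for $M$ is a closed oriented 4-manifold that is stably diffeomorphic to $M$ and contains an admissible family of three nuclei.

**Lemma 6.2.** *If $M$ has a model $X$, then $M_n$ has infinitely many smooth structures for all large $n$ with $\chi(M_n)\equiv\chi(X)\pmod4$.*

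*Proof.* Suppose $X_r\cong M_s$. For large $j$, insert a block with $(\chi,\sigma)=(4j,0)$ in one nucleus. The result is homeomorphic to $X_{2j}\cong M_{s-r+2j}$. Apply Proposition 2.2 to another nucleus. $\square$

**Proof of Theorem A(1).** Take $X\sim M$ from Propositions 4.2 and 5.2. Insert a block of signature $\sigma(M)-\sigma(X)$ in one nucleus. By Lemma 4.1, the result is a model for $M$. We call it the *symplectic model*.

It satisfies $\chi+\sigma\equiv0\pmod4$. So Lemma 6.2 applies to all large $n$ with $b^+(M_n)-b_1(M)$ odd. The manifolds produced there are minimal and symplectic, by (F1) and Lemma 2.1. $\square$

**Proof of Theorem A(3).** Apply the preceding proof to $M\#\overline{K3}$. For large $n$ with $b^+(M_n)\equiv2\pmod 4$, it gives a symplectic manifold
$$Y\approx(M\#\overline{K3})_{n-22}$$
with a Lagrangian nucleus and $b^+(Y)\equiv3\pmod4$. Since $K3\#\overline{K3}\approx\#22(S^2\times S^2)$, we have $Y[m]\#K3\approx M_n$.

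Bauer [Bau] considers the connected sum of two almost complex 4-manifolds, each with $b_1=0$, $b^+\equiv3\pmod4$ and odd Seiberg–Witten invariant. He proves that the sum of their spin$^c$ structures has nonzero Bauer–Furuta invariant. By Lemma 2.1 and (F2), $Y[m]\#K3$ therefore has two classes with nonzero invariant whose difference is $4m\,\mathrm{PD}[T]$.

On a given oriented manifold with $b^+>1$, only finitely many classes have nonzero invariant [IL]. Consider the nonzero differences of these classes modulo torsion. Their greatest divisibility is a finite invariant of the oriented manifold, and it is at least $4m$ for $Y[m]\#K3$. So infinitely many diffeomorphism types occur. $\square$

## 7. Proof of Theorem A(2)

By Lemma 6.2 and part (1), it suffices to find a model with $\chi+\sigma\equiv2\pmod4$.

### 7.1. An involution

Let $\alpha\in\pi\setminus\pi_\infty$ have order two. Choose $\iota:\mathbb{RP}^2\to M$ that sends the generator of $\pi_1$ to $\alpha$.

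**Lemma 7.1.** *There are a closed 4-manifold $Q\sim\emptyset$ with $\chi(Q)\equiv2\pmod4$ and a torus $T_Q\subset Q$ of square zero, with the following properties.*

1. *On $T_Q$, the map $f$ is a projection to a circle followed by a loop representing $\alpha$.*
2. *$Q$ has a minimal symplectic double cover $\widehat Q$, in which the preimage of $T_Q$ is a connected symplectic torus $\widehat T$ with simply connected complement.*

*Proof.* Consider the involutions $\tau_1=\operatorname{diag}(1,1,-1)$ and $\tau_3=-I$ of $\mathbb R^3$. Put $i=1$ if $\iota^*w_2(M)=0$, and $i=3$ otherwise.

Take a round disc in $\mathbb R^2\times0$ centred at the origin, with two holes exchanged by $-I$. Thicken it to a genus two handlebody $V$ invariant under both involutions. Both reverse the orientation of $\partial V$, and $\tau_3$ acts freely on $\partial V$. The outer rim $e\subset\partial V$ is a nonseparating circle, fixed by $\tau_1$ and rotated by $\tau_3$.

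On $\partial V\times\partial V$, the involution $\tau=(\tau_i,\tau_3)$ is free and preserves orientation. We construct the tori (2) equivariantly, with $k=8$.

Choose standard curves $\gamma_1,\dots,\gamma_4$ on $\partial V$, with $\gamma_1$ meeting $e$ once. For $j\le4$, put
$$z_j=\gamma_j,\qquad\gamma_{j+4}=\tau_i\gamma_j,\qquad z_{j+4}=\tau_3z_j.$$
Away from these curves and from $e$, add handles $H_1,\dots,H_8$ to the first factor, with $H_{j+4}=\tau_iH_j$. Do this by attaching small 1-handles to $V$ in $\mathbb R^3$, obtaining a handlebody $V'$. Likewise add handles $L_1,\dots,L_8$ to the second factor, with $L_{j+4}=\tau_3L_j$.

We obtain surfaces $\Sigma=\partial V'$ and $B$, both of genus ten. The involution exchanges the 24 tori (2) in pairs. The torus $\widehat T=e\times e$ is invariant, and it lies in the further product region $\Sigma^\circ\times B^\circ$.

Put $Q'=(\Sigma\times B)/\tau$. It has Euler characteristic $18^2/2=162$, and it bounds $W=(V'\times B)/\tau$.

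Let $\lambda$ be the orientation line bundle of $B/\tau_3$, and put $\ell=w_1(\lambda)$. The manifold $W$ has codimension zero in the total space of $\lambda^{\oplus i}\oplus\mathbb R^{3-i}$. So $w(W)$ is pulled back from
$$(1+\ell+\ell^2)(1+\ell)^i=\begin{cases}1,&i=1,\\1+\ell^2,&i=3.\end{cases}$$
Let $f$ be the composite $W\to B/\tau_3\to\mathbb{RP}^2\xrightarrow{\iota}M$, where the middle map classifies $\ell$. Our choice of $i$ gives $f^*w_2(M)=w_2(W)$. Hence $W$ has an $M$-structure, and $Q'$ is null-bordant.

The tori (2) descend to twelve tori in $Q'$. On each of them, $f$ factors through a loop that is null-homotopic in $\mathbb{RP}^2$. Sum with a K3 surface along each, and call the result $Q$. Then $Q\sim\emptyset$ and $\chi(Q)=162+12\cdot24\equiv2\pmod4$. The torus $T_Q=\widehat T/\tau$ projects to the one-sided circle $e/\tau_3$, which gives (1).

The double cover $\widehat Q$ is a sum of $\Sigma\times B$ with 24 K3 surfaces. By Lemma 5.1 and (F1), it is minimal and symplectic, and $\widehat T$ is symplectic. The form need not be equivariant. The curves in (2) normally generate $\pi_1(\Sigma\times B)$, so $\widehat Q$ is simply connected.

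It remains to kill the meridian of $\widehat T$. The torus $\gamma_1\times z_1$ meets $\widehat T$ once and misses the tori (2). So the meridian is a commutator, one of whose entries is $\gamma_1\times\{q\}$ with $q\notin e$.

Move $q$ to $x_1$ along a path in $B\setminus e$ that avoids $L_j$ for $j\ne1$. This carries the loop, in the complement of $\widehat T$, to the boundary of the simply connected piece glued in at $\gamma_1\times x_1$. Hence the meridian is trivial, and (2) follows. $\square$

Take $X\sim M$ and $T_0$ from Proposition 5.2, for this element $\alpha$. By Lemma 7.1(1), we can form the sum $X'$ of $X$ and $Q$ along $T_0$ and $T_Q$, with $X'\sim M$.

The group $\pi_1(Q\setminus T_Q)$ is $\mathbb Z/2$. It is generated by a loop on $\partial\nu T_Q$, and the meridian is trivial in it. By van Kampen's theorem, $\pi_1X'$ is a quotient of $\pi_1X$, compatibly with $f_*$. So $f_*:\pi_1X'\to\pi$ is an isomorphism.

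Choose a finite quotient $G$ of $\pi$ in which $\alpha$ survives. The $G$-cover of $X'$ is obtained from the $G$-cover of $X$ by summing with a separate copy of $\widehat Q$ along each of the $|G|/2$ components of the preimage of $T_0$. By (F1) this cover is minimal and symplectic, and all the lifted nuclei are Lagrangian.

Finally, insert a block to correct the signature. Lemma 4.1 shows that the result is a model. Since $16$ divides $\sigma(Q)$, it has $\chi+\sigma\equiv2\pmod4$.

### 7.2. A free subgroup

Suppose that $F_2\subset\pi$ meets $\pi_\infty$ trivially. Let $U=\natural^2(S^1\times B^3)$, whose double is $M^0=\#^2(S^1\times S^3)$.

Let $X$ and $X^0$ be the symplectic models for $M$ and $M^0$, both constructed with $\alpha=1$. Each contains a symplectic torus $T_0$ of square zero, disjoint from the nuclei, that lifts homeomorphically to every cover.

Embed $U$ in $X$, away from the nuclei, so as to induce the given inclusion $F_2\subset\pi$. Embed $U$ in $X^0$, reversing orientation, so as to induce an isomorphism on $\pi_1$. Put
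$$X'=(X\setminus\operatorname{int}U)\cup_{\partial U}(X^0\setminus\operatorname{int}U).$$
We show that $X'$ is the required model.

**The stable class.** We have $X^0_r\cong M^0_s$ for some $r$ and $s$. Homotopic embedded graphs in a 4-manifold are isotopic, and every automorphism of $F_2$ is induced by a diffeomorphism of $U$. So we may assume that this diffeomorphism carries $U$ to one half of the double $M^0$. Hence
$$(X^0\setminus\operatorname{int}U)\#r(S^2\times S^2)\cong U\#s(S^2\times S^2).$$
Every diffeomorphism of $\partial U$ extends over $U$ [LP], so $X'_r\cong X_s$.

Also $\chi(X')=\chi(X)+\chi(X^0)+2$. The manifold $X^0$ is symplectic with signature zero, so $4$ divides $\chi(X^0)$. Thus $X'$ has $\chi+\sigma\equiv2\pmod4$.

**Admissibility.** Each component of the preimage of $U$ in $\widetilde X$ is a properly embedded copy of the universal cover $\widetilde U$, which is a thickened infinite tree. The cover $\widetilde{X'}$ is obtained by replacing each of these copies by $\widetilde{X^0}\setminus\operatorname{int}\widetilde U$.

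Let $C\subset\widetilde{X'}$ be a compact neighbourhood of a given compact set. Write $C=C_0\cup C_1\cup\dots\cup C_t$. Here $C_0$ lies in $\widetilde X$, and $C_j$ lies in the piece that replaces the copy $\widetilde U_j$.

Choose a 4-ball $\mathcal B_j\subset\widetilde U_j$ by thickening a large finite subtree, so that its boundary contains a neighbourhood of $C_0\cap C_j$ in $\partial\widetilde U_j$. Let $\delta_j\subset\partial\mathcal B_j$ be one of the 3-discs along which $\mathcal B_j$ is cut from the tree. Let $\Delta_j$ be the complementary 3-disc in $\partial\mathcal B_j$. It contains $C_0\cap C_j$.

Starting at $\delta_j$, we can travel to infinity inside $\widetilde U_j$ while avoiding $C_0$ and the interiors of all the balls. Every point of $\widetilde X$ lies within a bounded distance of a lift of $T_0$. So there are distinct lifts $T_j$ far from $C_0$ and the balls, and disjoint arcs from $\delta_j$ to $\partial\nu T_j$ whose interiors avoid these sets.

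Let $\mathcal N_j$ be the union of $\mathcal B_j$, the thickened arc, and $\nu T_j$. It is a tubular neighbourhood of $T_j$. It meets $C_0$ only in the set $C_0\cap C_j\subset\Delta_j\subset\partial\mathcal N_j$.

Make the same construction in the $j$th copy of $\widetilde{X^0}$, using the same ball in $\widetilde U$. This gives a tubular neighbourhood $\mathcal N_j'$ of a symplectic torus, whose boundary contains the corresponding disc $\Delta_j'$.

By residual finiteness, $C_0\cup\bigcup\mathcal N_j$ embeds in a finite cover of $X$, and each $C_j\cup\mathcal N'_j$ embeds in a finite cover of $X^0$. Let $Y$ be the symplectic sum of these $t+1$ closed manifolds along the $t$ pairs of tori. It has $b^+>1$.

As a smooth manifold, $Y$ is obtained by removing the interiors of $\mathcal N_j$ and $\mathcal N'_j$ and gluing their boundaries. Any two equally oriented embeddings of a 3-disc in a connected 3-manifold are isotopic. So we can isotope each gluing map to agree with the given identification $\Delta_j\to\Delta_j'$.

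The pieces $C_0,\dots,C_t$ now fit together to give an embedding $C\subset Y$. The nuclei in $C$ lie away from the gluing regions, so they are Lagrangian. Thus the nuclei of $X'$ are admissible. This completes the proof of Theorem A. $\square$

## 8. Proof of Theorem B

We need three further results.

- For a finite group $G$, there are only finitely many stable diffeomorphism classes of closed oriented 4-manifolds with group $G$ and given signature. Indeed, there are finitely many normal 1-types, and on each of their bordism groups the signature has finite kernel [Kr, HK1].
- Suppose two closed oriented 4-manifolds with finite fundamental group are stably homeomorphic and have the same Euler characteristic. If one of them topologically splits off $S^2\times S^2$, then they are homeomorphic [HK2, Theorem B].
- A simply connected minimal symplectic 4-manifold is irreducible: in any smooth connected sum decomposition, one summand is a homotopy sphere [HaK].

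Orient $M$ so that $\sigma=\sigma(M)\le0$. Then $b=b^+$ and $\chi+\sigma=2+2b$.

**Part (1).** Choose $t\ge0$ so that $M'=M\#t\,\overline{K3}$ has signature in $[0,16)$. Only finitely many stable classes of $M'$ occur. For each of them fix the symplectic model. If $|G|$ is even, fix also a model from §7.1.

By hypothesis, one of these finitely many manifolds, say $X$, is a model for $M'$ with $\chi(X)\equiv\chi(M)\pmod4$. If $t>0$, insert the sum of $t$ K3 blocks in its first nucleus. By (6), the result is stably homeomorphic to $M$. Its Euler characteristic is
$$\chi(X)+24t\le\chi(X)+24+\tfrac32|\sigma|.$$

If $C$ is large enough, the difference from $\chi(M)$ is $4j$, with $j$ in the range of Lemma 6.1. Insert a block with $(\chi,\sigma)=(4j,0)$ in the second nucleus. The result $X''$ is stably homeomorphic to $M$, has the same Euler characteristic, and topologically splits off $S^2\times S^2$. So $X''\approx M$.

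Knot surgery in the third nucleus gives infinitely many smooth structures $X''[m]$. Their universal covers are minimal and symplectic, by Proposition 5.2, §7.1, (F1) and Lemma 2.1. Hence these covers are irreducible.

Suppose $X''[m]=Y\#Y'$. Since $G$ is finite, one summand, say $Y'$, is simply connected. The universal cover then has $|G|$ summands $Y'$. For $|G|>1$ this forces $Y'$ to be a homotopy sphere. For $|G|=1$ the manifold is its own universal cover. In both cases $X''[m]$ is irreducible.

**Part (2).** The manifold $M\#|\sigma|\mathbb{CP}^2$ is stably diffeomorphic to one of finitely many fixed manifolds $M^*$ of signature zero. If $C$ is large, we can choose $n\ge1$ in the range of Theorem A for $M^*$, with $b^+(M^*_n)=b$.

Since the universal cover of $M$ is not spin, $M\#\mathbb{CP}^2\#\overline{\mathbb{CP}}{}^2\cong M\#(S^2\times S^2)$ [GS, §5.2]. So $M^*_n\#|\sigma|\overline{\mathbb{CP}}{}^2$ is stably diffeomorphic to $M$. It has the same Euler characteristic as $M$, and is therefore homeomorphic to $M$.

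By hypothesis, at least one of the constructions for Theorem A(1), Theorem A(3) and §7.1 applies to $M^*_n$. Blow up the resulting manifolds $|\sigma|$ times, away from the nuclei. In the first and third cases, the relevant finite cover remains symplectic with Lagrangian nuclei. In the case of Theorem A(3), blow up the summand $Y$, which remains symplectic with the same $b^+$. The same arguments then distinguish infinitely many smooth structures on $M$. $\square$
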